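\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\renewcommand{\P}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}
\title{\bf Indecomposable Motivic Cohomology Classes on All but Finitely Many Fibres}
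\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let a class in $CH^2(X,1)$ move in a one-parameter family of surfaces. We prove that if its Chern class is indecomposable on one fibre, then the class is indecomposable on all but finitely many fibres. This includes the fibres where the Picard number jumps, which may be dense. The same holds for $CH^r(X,1)$ on varieties of any dimension.
\end{abstract}

\section{Introduction}

Let $X$ be a smooth projective variety over $\C$. We call $Z\in CH^r(X,1)$ {\it decomposable} if a nonzero multiple of $Z$ lies in the image of
$$CH^{r-1}(X)\otimes\C^*\to CH^r(X,1),$$
and {\it indecomposable} otherwise. Decomposable classes have zero truncated Chern class
$$c^{\rm tr}(Z)\in H^{2r-1}_{\cD}(X,\Q(r))\,/\,Hg^{r-1}(X)\otimes\C/\Q(1),$$
where $Hg^{r-1}(X)$ denotes the Hodge classes in degree $2r-2$.

The main theorem of M\"uller-Stach \cite{MS} concerns a family of surfaces $X_t$, $t\in S$, with cycles $Z_t\in CH^2(X_t,1)$ supported on two smooth transversal curves. It assumes that a logarithmic Kodaira--Spencer pairing has no left kernel and that the two curves generate the generic N\'eron--Severi group over $\Q$. Its proof shows that $c^{\rm tr}(Z_t)\ne0$ outside countably many proper analytic subsets of $S$. Many other families have been treated since, by infinitesimal invariants, Picard--Fuchs equations and degeneration \cite{Col,CL,CDKL,MaS,NS}. These arguments also give indecomposability on the very general fibre. When $S$ is a curve over $\overline\Q$, such a statement allows every algebraic point to be an exception.

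Some information on the exceptions is known. Hilbert irreducibility, used as in \cite{Te}, produces many algebraic points with generic behaviour. Baldi--Urbanik \cite{BU} and Kerr--Tayou \cite{KT} control the positive-dimensional components of atypical loci and torsion loci. Neither method bounds the isolated exceptions. We prove that over a curve there are finitely many.

\begin{theorem}[FINITENESS OF DECOMPOSABLE FIBRES]\label{main}
Let $f:\cX\to S$ be a smooth projective morphism to a smooth connected complex algebraic curve, and let $\cZ\in CH^r(\cX,1)$. Suppose that $c^{\rm tr}(Z_t)\neq0$ for one $t\in S(\C)$.\\
{\bf Then:} $Z_t$ is indecomposable for all but finitely many $t\in S(\C)$.
\end{theorem}

There is no assumption on the support of the cycle, the Kodaira--Spencer map, the monodromy or the Picard groups. By pulling back to the normalization of a curve, we get the following for a base of any dimension.

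\begin{corollary}
Under the hypotheses of the main theorem of \cite{MS}, or of its variant, every irreducible curve through a very general point of $S$ contains only finitely many $t$ for which $Z_t$ is decomposable.
\end{corollary}

Theorem \ref{main} resembles the relative Manin--Mumford theorems for abelian schemes \cite{MZ,GH}, but it is not a statement about torsion values. A decomposable $Z_t$ has a multiple of the form $\sum D_j\otimes a_j$. The numbers $a_j$ are arbitrary, and the classes $D_j$ may exist only on that fibre. For a non-isotrivial family of K3 surfaces, the fibres with extra classes are dense \cite{Og}. So even a bound on the multiple would leave infinitely many different conditions, and the algebraicity of zero loci of normal functions \cite{BP} would not give finiteness. Most of sections 4 and 5 is designed to treat all possible jumps at once.

The paper is organized as follows. Section 2 attaches to $\cZ$ an extension of local systems and translates decomposability into the existence of a Galois-stable subspace. Section 3 collects the $p$-adic Hodge theory we use. Section 4 puts all such subspaces, whatever the Picard number, into one compact family, and shows that no relevant member of it is $\Q_p$-rational at the Gauss point of the curve. Section 5 deduces the theorem by working at two primes.

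Several ideas come from earlier work. Reduction modulo $p$ is used for torsion problems in \cite{Ra,Cole}. The relation between Hodge--Tate decompositions and Lie algebras of Galois groups is due to Sen \cite{Sen}. We compare $p$-adic and complex period maps through their Taylor series as Lawrence and Venkatesh do \cite{LV}. The last step of our proof is analogous to the discreteness theorem of \cite{LZ}.

Section 6 contains two examples.

\medskip\noindent{\bf Example 1:} For surfaces through a fixed nodal curve, it suffices that the functions defining the cycle are not all constant. This is condition (1) in \cite{MS}.

\begin{theorem}\label{pencil}
Let $B=\bigcup B_i\subset\P^3$ be a reduced nodal curve, and let $f_i\in\C(B_i)^*$ be functions, not all constant, with $\sum{\rm div}(f_i)=0$. Let $d\ge4$ be such that $\mathcal I_B(d-1)$ is globally generated. Then $\sum B_i\otimes f_i$ is indecomposable on all but finitely many members of a general pencil of surfaces of degree $d$ containing $B$.
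\end{theorem}

\noindent{\bf Example 2:} In \cite[6.3]{MS} a cycle $Z_t$ is constructed on the quintics
$$X_t:\quad x_0x_1^4+x_1x_2^4+x_2x_0^4+x_3^5+t\,x_3x_1^4=0,$$
and section 7 of that paper asks whether $Z_0$ is indecomposable on the Shioda surface $X_0$. The answer is no.

\begin{theorem}\label{shioda}
The cycle $Z_t$ is indecomposable for all but finitely many $t\in\C$. The cycle $Z_0$ is decomposable.
\end{theorem}

So the finite set in Theorem \ref{main} need not be empty. Section 7 states what remains open over bases of higher dimension.

\section{Higher Chow Cycles and Extensions}

\subsection{The Extension Attached to a Family}

Let $\Sigma\subset S(\C)$ be the set of $t$ for which $Z_t$ is decomposable. The Hodge classes of a very general fibre span a local system $Hg_{\rm gen}$, which consists of Hodge classes on every fibre. The Chern classes of the $Z_t$ define a holomorphic section $\nu$ of the family of generalized complex tori attached to $R^{2r-2}f_*\Z(r)/Hg_{\rm gen}$. By hypothesis no multiple of $\nu$ vanishes identically. Hence $c^{\rm tr}(Z_t)\ne0$ outside a countable set. We are therefore free to remove finitely many points from $S$ and to pass to finite covers.

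Write $\cZ=\sum\cZ_i\otimes f_i$ and $U=\cX\setminus\bigcup\cZ_i$. We may assume that the pair $(\cX,U)$ is topologically locally trivial over $S$. Let $\overline S$ be the smooth completion of $S$. By resolution and semistable reduction we may assume that $U$ has a smooth projective compactification $\overline U\to\overline S$ with reduced fibres, in which $\overline U\setminus U$ has simple normal crossings. We may also assume that over $S$ the morphism is smooth and the divisor has relative normal crossings.

The forms $\dlog f_i$ define a class $[Z_t]\in H^{2r-1}_{|Z_t|}(X_t,\Q(r))$ of type $(0,0)$. It is nonzero because the $f_i$ are not all constant on the fibre. It dies in $H^{2r-1}(X_t,\Q(r))$ for reasons of weight. Let $V_t\subset H^{2r-2}(U_t,\Q(r))$ consist of the classes whose residue is a multiple of $[Z_t]$, and let $H_t$ be the image of $H^{2r-2}(X_t,\Q(r))$. We get an extension of admissible variations
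\begin{equation}\label{ext}
0\to H\to V\xrightarrow{\ \eps\ }\Q(0)\to0,
\end{equation}
with $H$ pure of weight $-2$. After dividing $H_t$ by its largest substructure of type $(-1,-1)$, the class of this extension is $c^{\rm tr}(Z_t)$, see \cite[2.3]{MS}. We write $V_p$ for the $p$-adic realization of $V$ and $(E,\nabla,F)$ for its de Rham realization.

\subsection{Monodromy}

Let $G\subset GL(V_t)$ be the Zariski closure of the monodromy group. After a finite cover it is connected. For $\tau\in H_t$ write $\tau\eps$ for the endomorphism $v\mapsto\eps(v)\tau$, and put
$$T=\{\tau\in H_t : 1+\tau\eps\in G\}.$$
A monodromy-stable subspace of $V_t\otimes\C$ on which $\eps$ is nonzero contains $T$.

\begin{lemma}\label{mono}
$T$ is a subvariation of $H$. If $T\subset F^{-1}$, then $c^{\rm tr}(Z_t)$ vanishes for all $t$ or for none. If $T\not\subset F^{-1}$, then $c^{\rm tr}(Z_t)\neq0$ for very general $t$.
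\end{lemma}

\begin{proof}
By \cite{An}, $G$ is normal in the Mumford--Tate group of a very general fibre. So $T$ is a sub-Hodge structure there. Since it is monodromy-stable, it is a subvariation.

The group $G/T$ is the algebraic monodromy group of $H$, hence semisimple. It acts on $V/T$, so $(V/T)^G$ surjects onto $\Q(0)$. By the theorem of the fixed part \cite{SZ}, $(V/T)^G$ is a constant mixed Hodge structure. Thus $V/T$ is induced from a constant extension by the constant direct summand $(H/T)^G$ of $H/T$. If $T\subset F^{-1}$, then $T$ has type $(-1,-1)$. In that case $c^{\rm tr}(Z_t)=0$ if and only if the constant extension splits modulo classes of type $(-1,-1)$, and this does not depend on $t$.

Finally, if $c^{\rm tr}(Z_t)=0$ for very general $t$, then $\nu$ is torsion. So $V/Hg_{\rm gen}$ splits, and $T\subset F^{-1}$.
\end{proof}

It remains to show that $\Sigma$ is finite when
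\begin{equation}\label{hyp}
T\not\subset F^{-1}.
\end{equation}
We assume (\ref{hyp}) until the end of section 5. Fix a projector $\pr:H\to T$ of variations of Hodge structure. Fix a finitely generated field $k\subset\C$ over which all the geometric data and the de Rham realization of $\pr$ are defined.

\subsection{Decomposable Fibres}

\begin{lemma}\label{lambda}
Let $t\in\Sigma$. There is a subspace $\Lambda_t\subset V_t$ with $\eps(\Lambda_t)\ne0$ and the following property. For every prime $p$, an open subgroup of the Galois group of $k(t)$ preserves $\Lambda_t\otimes\Q_p$ and acts on $(\Lambda_t\cap H_t)\otimes\Q_p$ by the cyclotomic character. Moreover $t\in S(\overline k)$.
\end{lemma}

\begin{proof}
Let $nZ_t=\sum D_j\otimes a_j$ with $n\neq0$ and $D_j$ irreducible, and put $Y=|Z_t|\cup\bigcup D_j$. By localization \cite{Bl}, the cycle $nZ_t-\sum D_j\otimes a_j$ on $Y$ is the boundary of some $\alpha\in CH^r(X_t\setminus Y,2)$. The class $[\alpha]\in H^{2r-2}(X_t\setminus Y,\Q(r))$ has residue $n[Z_t]$, since constants contribute nothing. So $[\alpha]$ lies in the image of $V_t$.

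Let $\Lambda_t$ be the preimage of $\Q[\alpha]$ in $V_t$. Then $\Lambda_t\cap H_t$ is spanned by the classes of the $D_j$, twisted by $\Q(1)$. All these data are defined over a finitely generated extension of $k(t)$, whose Galois group has open image in that of $k(t)$. This proves the first assertion.

If $t$ were transcendental over $k$, then $\Lambda_t$ would be stable under a subgroup of finite index of the monodromy group, hence under $G$. Then $T\subset\Lambda_t\cap H_t\subset F^{-1}$, against (\ref{hyp}).
\end{proof}

We also write $\Lambda_t$ for $\Lambda_t\otimes\Q_p$. Nothing is known about its dimension or its position in the integral lattice.

\section{Auxiliary Results in $p$-adic Hodge Theory}

\subsection{Models and Comparison}

Spread the data out over a smooth $\Z$-algebra with fraction field $k$. For every large prime $p$ this algebra embeds in some $W=W(\F_q)$: take a sufficiently general lift of a closed point. We obtain an embedding $k\subset K=W[1/p]$, which we extend to algebraic closures. We also obtain models over $W$ with the same smoothness and normal crossing properties as in 2.1.

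Let $\eta$ be the Gauss point of the Berkovich curve $\overline S^{\rm an}_K$. Its completed residue field $\cH$ is discretely valued, with residue field $\F_q(S)$. Put $G_\eta={\rm Gal}(\overline\cH/\cH)$, and let $C$ be the completion of $\overline\cH$.

A {\it chart} is a nonempty affine open ${\rm Spf}\,A^+$ of the formal completion of $\overline S_W$ with an \'etale coordinate $z$ whose zero locus, possibly empty, is the boundary. Put $A=A^+[1/p]\subset\cH$. Let $\overline A\subset\overline\cH$ be the union of the finite normal $A$-algebras that are \'etale over $A[1/z]$. Let $\widehat A$ be the completion of $\overline A$ for the spectral norm, and let $\Pi={\rm Gal}(\overline A/A)$. We regard $V_p$ as a representation of $\Pi$, and so of $G_\eta$.

The Berkovich spectra $\cM(\widehat A)\to\cM(A)$ are compact, and $\Pi$ is transitive on the fibres. The map $\widehat A\to C$ defines a point above $\eta$, also denoted $\eta$. We write $V_p^\otimes$ and $E^\otimes$ for corresponding tensor constructions, allowing duals and Tate twists.

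\begin{theorem}[Faltings]\label{falt}
For large $p$, $E$ extends to a filtered logarithmic $F$-isocrystal on the formal completion of $\overline S_W$, with nilpotent residues. On every chart there is a functorial isomorphism
$$V_p\otimes_{\Q_p}\mathbb B\cong E\otimes_A\mathbb B,$$
where $\mathbb B$ is the logarithmic crystalline period ring of $\overline A$ with its connection. It respects the Galois actions, Frobenii, connections and filtrations, and the sequence {\rm(\ref{ext})}.
\end{theorem}

For the direct images of $U\to S$ and $\cX\to S$ this is the relative logarithmic comparison theorem \cite[Theorems 6.2, 6.3]{Fa}. It passes to subobjects by \cite[Theorem 2.6]{Fa} and its logarithmic form. The logarithmic construction is written out in \cite{LYZ}. The subobject $V_p$ corresponds to $E$ because the comparison respects residues and classes of units. This can be checked on a single fibre.

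We use three standard consequences.

\medskip\noindent{\bf (A) The Hodge--Tate matrix.}
Put $E^j=\gr_F^{-j}E$ and $\gr E=\bigoplus E^j$. Let $\Theta$ act on $E^j$ by $j$, and let $\theta:E^j\to E^{j+1}$ be induced by $\nabla_{z\partial_z}$. Evaluate the crystal at the Teichm\"uller lift of a system of $p$-power roots of $z$ and take $\gr^0$. This gives an isomorphism $M:V_p\otimes\widehat A\to\gr E\otimes_A\widehat A$. By Taylor's formula,
\begin{equation}\label{equi}
M(gv)=\exp(\kappa(g)\theta)\,\chi(g)^{\Theta}\,g(M(v))\qquad(g\in\Pi,\ v\in V_p).
\end{equation}
Here $\chi$ is the cyclotomic character, $\kappa$ is the Kummer cocycle of $z$ with a suitable sign, and the last $g$ acts on coefficients. The same holds for tensor constructions. For $y\in\cM(\widehat A)$ and $\Lambda\subset V_p$, let $M_y(\Lambda)$ be the span of the image of $\Lambda$ in the fibre at $y$.

\medskip\noindent{\bf (B) Subrepresentations at the Gauss point.}
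$V_p$ is a crystalline representation of $G_\eta$ in the sense of \cite{Br1}. By \cite[\S\S3--4]{Br1}, a $G_\eta$-stable subspace $V'\subset V_p^\otimes$ corresponds under the comparison to a subspace $E'\subset E^\otimes_\cH$ stable under $\varphi$ and $\nabla$. With the induced filtration $E'$ is weakly admissible, and $M_\eta(V')=\gr E'\otimes C$. In particular $M_\eta(V')$ is $\theta$-stable.

\medskip\noindent{\bf (C) Residue discs.}
After an unramified extension, a residue disc $D$ is an open unit disc with a parameter $x$. If $D$ contains a boundary point, we take it as the centre. Let $E_0$ be the fibre at the centre, with its Frobenius $\varphi$ and the residue $N$ of $\nabla$. Dwork's trick gives a Frobenius-equivariant isomorphism
$$\iota:E_0\otimes\cO(D)\to E|_D,\qquad \nabla\iota(e)=\iota(Ne)\,dx/x .$$
At a classical point $t\in D$ other than the centre, $V_{p,t}$ is semistable. Up to unramified extension of scalars, its module $D_{\rm st}$ is $E_0$, with monodromy operator a nonzero multiple of $N$. The identification of $D_{\rm st}\otimes\overline K$ with $E_t$ is $\iota_t\circ\exp(bN)$ for a scalar $b$ depending on the branch of the logarithm. One obtains this by specializing Theorem \ref{falt} to $t$ and evaluating $\iota$ at the Teichm\"uller lift of a system of $p$-power roots of $x(t)$.

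\subsection{The Galois Group at the Gauss Point}

The first lemma is a variant of de Jong's extension theorem \cite{dJ}. It has a direct proof because we may shrink the chart.

\begin{lemma}\label{spread}
A $G_\eta$-stable subspace $V'\subset V_p^\otimes$ is $\Pi$-stable on a sufficiently small chart.
\end{lemma}

\begin{proof}
After taking the determinant and a Tate twist, $V'$ is a line and $E'$ has its Hodge jump at $0$. By weak admissibility $E'$ has slope $0$. Shrink the chart so that $z$ is a unit and $E^\otimes$ has constant Newton polygon. Then $E^\otimes$ has a slope filtration, with steps $E^{<0}\subset E^{\le0}$ \cite[\S4]{Ke}, and $E'\subset E^{\le0}_\cH$.

Let $\widetilde\cH$ be the completed maximal unramified extension of $\cH$. Let $\widetilde A^+\subset\widetilde\cH$ be the completed union of the finite \'etale $A^+$-algebras, and put $\widetilde A=\widetilde A^+[1/p]$ and $R=\widetilde A^+/p$. The line $E'\otimes\widetilde\cH$ has a generator $e$ with $\varphi e=e$. It is horizontal, because Frobenius is divisible by $p$ on differentials.

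We claim that $e\in E^\otimes\otimes\widetilde A$. The unit-root isocrystal $E^{\le0}/E^{<0}$ has a $\varphi$-fixed basis over $\widetilde A$ \cite[\S3]{Ke}, and the image of $e$ is a $\Q_p$-linear combination of this basis. So $e=e_0+e_1$ with $e_0\in E^{\le0}\otimes\widetilde A$ and $e_1\in E^{<0}\otimes\widetilde\cH$. The vector $u=e_1-\varphi e_1=\varphi e_0-e_0$ has coefficients in $\widetilde A$. Pass to Witt vectors of perfections. There $\varphi^{-1}$ is topologically nilpotent on $E^{<0}$, so
$$e_1=-\sum_{n\ge1}\varphi^{-n}u$$
has coefficients in $W(R^{\rm perf})[1/p]\cap\widetilde\cH$. The ring $R$ is normal, and the residue field of $\widetilde\cH$ is separable over its fraction field. So that residue field meets $R^{\rm perf}$ in $R$. By successive approximation modulo $p$, the intersection above is $\widetilde A$. This proves the claim.

Now $e\in E^\otimes\otimes\mathbb B$ is horizontal, $\varphi$-fixed and in $F^0$. The fundamental exact sequence \cite[\S6.2]{Br2} shows that $e\in V_p^\otimes$, and by (B) it spans $V'$. The group $\Pi$ acts on $e$ through $\pi_1(\Spec A^+/p)$, onto which $G_\eta$ surjects. Hence $\Pi e=G_\eta e\subset V'$.
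\end{proof}

Put $T^j=\gr_F^{-j}T_{\rm dR}\subset E^j$ and $T^{>0}=\bigoplus_{j>0}T^j$. Condition (\ref{hyp}) says that $T^j\ne0$ for some $j\ge2$. From now on we identify $V_p\otimes C$ with $\gr E\otimes C$ by $M_\eta$.

\begin{lemma}\label{big}
Let $P\subset GL(V_p)$ be an algebraic subgroup over $\Q_p$ that is normalized by $G_\eta$. If $\theta\in\Lie P\otimes C$, then $\tau\eps\in\Lie P\otimes C$ for all $\tau\in T^{>0}\otimes C$.
\end{lemma}

\begin{proof}
By (B), $\Lie P$ corresponds to a $\nabla$-stable subspace $\mathfrak p\subset\End E_\cH$. The two become equal over the fraction field of the period ring of $\cH$. So $\mathfrak p$ is the Lie algebra of a connected algebraic subgroup $P'\subset GL(E_\cH)$. Put $\partial=z\partial_z$. The hypothesis says that $\theta\in\gr^{-1}\mathfrak p$. Thus there is $a\in\mathfrak p$ such that $\nabla_\partial-a$ preserves the filtration $F$.

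Apply the Taylor map $e\mapsto\sum\nabla_\partial^n(e)u^n/n!$. It turns $F$ into a filtration $F(u)$ of $E_\cH[[u]]$, and $a$ into some $a(u)\in\mathfrak p[[u]]$. The operator $d/du-a(u)$ preserves $F(u)$. The solution of $g'=a(u)g$ with $g(0)=1$ lies in $P'(\cH[[u]])$, and $F(u)=g(u)F$. So the formal curve $F(u)$ lies in the orbit $P'F$ in the flag variety.

Choose an abstract embedding $\cH\to\C$ over $k$. It defines a point of $S(\C)$, and $F(u)$ becomes the Taylor series of the complex period map there. By analytic continuation, the closure of $P'_\C F$ contains the period image of the universal cover of $S(\C)$. It therefore contains the monodromy orbit of $F$, and hence $G_\C F$. An orbit is open in its closure, so comparing tangent spaces at $F$ gives
$$T_{\rm dR}\,\eps\subset\mathfrak p+F^0\End E_\cH .$$
If $\tau\in F^{-j}T_{\rm dR}$ with $j>0$, it follows that $\tau\eps$ has the same symbol in $\gr^{-j}$ as an element of $F^{-j}\mathfrak p$. Now apply (B).
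\end{proof}

\section{An Obstruction to Decomposability}

\subsection{Linear Algebra}

Fix a chart and an integer $m\geq1$. Call an $m$-dimensional subspace $L$ of a geometric fibre of $\gr E$ {\it regular} if
$$L=\exp(c\theta)(L^0\oplus L^1),\qquad L^j\subset E^j,\quad\dim L^0=1,$$
for some scalar $c$.

\begin{lemma}\label{classical}
Let $t\in\Sigma\cap\cM(A)$, and let $y\in\cM(\widehat A)$ lie above $t$. Then $M_y(\Lambda_t)$ is regular.
\end{lemma}

\begin{proof}
Choose a finite extension $K'$ of $K(t)$ whose Galois group acts on $\Lambda_t$ as in Lemma \ref{lambda}. Since $H^1(K',\C_p(1))=0$ \cite{Ta}, there is $c\in\C_p$ with $\kappa(g)=c-\chi(g)g(c)$ on this group. By (\ref{equi}), the map $M'=\exp(-c\theta)M_y$ satisfies $M'(gv)=\chi(g)^\Theta g(M'v)$. So $M'$ is the Hodge--Tate decomposition of $V_{p,t}$, and $M'(\Lambda_t)$ is graded. As $\Lambda_t$ is an extension of $\Q_p$ by copies of $\Q_p(1)$, the degree $0$ occurs once and all other degrees are $1$.
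\end{proof}

The constant $c$ may be unbounded as $t$ varies, so we must also consider limits. Let $\cW$ be the Zariski closure of the regular subspaces in the Grassmann bundle of $\gr E$ over $\Spec A$. It is the closure of its generic fibre, and it is stable under $\exp(c\theta)$ and $\lambda^\Theta$ for scalars $c$ and $\lambda\neq0$.

\begin{lemma}\label{linear}
Let $L\in\cW(C)$ with $\eps(L)\ne0$.\\
{\rm(a)} Let $\tau\in\bigoplus_{j\ge2}E^j\otimes C$. If $L$ and $(1+\tau\eps)L$ are both regular, then $\tau=0$.\\
{\rm(b)} If $L$ is not regular, then $\theta L\subset L$ and $T^{>0}\otimes C\not\subset L$.
\end{lemma}

\begin{proof}
(a) After applying some $\exp(-c\theta)$ we may assume that $L$ is graded. Since $\eps\theta=0$, this only replaces $\tau$ by $\exp(-c\theta)\tau$. Write $(1+\tau\eps)L=\exp(c'\theta)L'$ with $L'$ graded. Both operators are the identity plus terms that raise the degree. Passing to terms of lowest degree gives $L'=L$.

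Thus $\exp(-c'\theta)(1+\tau\eps)$ preserves the graded space $L$, and so does each of its homogeneous components. The component of degree one is $-c'\theta$. Hence $\exp(c'\theta)$ preserves $L$, and so does $1+\tau\eps$. Therefore $\tau\in L$. As $L$ lives in degrees $0$ and $1$, we get $\tau=0$.

(b) Consider the pairs $(c,\exp(c\theta)(L^0\oplus L^1))$ in the product of $\mathbb A^1$ with the Grassmannian. They form a closed subset, whose closure over $\P^1$ surjects onto $\cW_C$. So $L$ lies above $c=\infty$. The subspaces above a finite $c$ are stable under
$$\exp(c\theta)\,\Theta\exp(-c\theta)=\Theta-c\theta .$$
Hence $L$ is $\theta$-stable.

A regular subspace contains the hyperplane $L_1=\exp(c\theta)L^1\subset\gr H$. Since $\pr$ is graded and commutes with $\theta$, we have $\dim\pr(L_1)\le\dim T^1$. The existence of a hyperplane with these two properties is a closed condition, so $L$ has one too. It must be $L\cap\gr H$, because $\eps(L)\ne0$. By (\ref{hyp}),
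$$\dim\pr(L\cap\gr H)\le\dim T^1<\dim T^{>0}.$$
As $\pr$ is the identity on $T^{>0}$, this proves (b).
\end{proof}

\subsection{The Obstruction}

\begin{proposition}\label{gauss}
No $\Q_p$-subspace $\Lambda\subset V_p$ with $\eps(\Lambda)\ne0$ satisfies $M_\eta(\Lambda)\in\cW$.
\end{proposition}

\begin{proof}
Suppose that $L=M_\eta(\Lambda)$ lies in $\cW$.

Assume first that $L$ is not regular. Then it is $\theta$-stable, and by (\ref{equi}) so is $M_\eta(g\Lambda)$ for every $g\in G_\eta$. Let $P$ be the intersection of the stabilizers of all the $g\Lambda$. It is normalized by $G_\eta$, and $\theta\in\Lie P\otimes C$. By Lemma \ref{big}, $L$ is stable under $\tau\eps$ for all $\tau\in T^{>0}$. So $L$ contains $T^{>0}$, against Lemma \ref{linear}(b).

Assume now that $L$ is regular. Let $P$ be the identity component of the Zariski closure of the image of $G_\eta$ in $GL(V_p)$. By Chevalley's theorem that closure is the stabilizer of a subspace of some $V_p^\otimes$. So $\theta\in\Lie P\otimes C$ by (B).

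By (\ref{equi}), $M_\eta(g\Lambda)$ is regular for all $g\in G_\eta$. Regularity is a constructible condition. Hence $hL$ is regular for all $h$ in a dense open subset $O$ of $P_C$. Fix $h\in O$ and $0\ne\tau\in T^j\otimes C$ with $j\ge2$. By Lemma \ref{big}, $1+a\tau\eps=\exp(a\tau\eps)$ lies in $P(C)$ for all $a\in C$. Then $(1+a\tau\eps)h\in O$ for all but finitely many $a$. Since $P$ preserves $\eps$, this contradicts Lemma \ref{linear}(a) for $hL$.
\end{proof}

We restate this in linear form. Choose $n$ such that the generic fibre of $\cW$ is cut out by forms of degree $n$ in the Pl\"ucker coordinates. Let $Y\subset\Sym^n\bigwedge^m\gr E$ be the subbundle generically spanned by the lines $(\det L)^n$ with $L\in\cW$. It is graded and $\theta$-stable. Put $V_p^\otimes=\Sym^n\bigwedge^mV_p$, and let
$$\mu:V_p^\otimes\to\Big(\big(\Sym^n\textstyle\bigwedge^m\gr E\big)/Y\Big)\otimes_A\widehat A$$
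be induced by $M$. It satisfies the analogue of (\ref{equi}). In particular $\Pi$ permutes the kernels of its specializations $\mu_y$ as it permutes the points $y$. For subspaces of dimension $m$, Lemma \ref{classical} and Proposition \ref{gauss} give
\begin{align}
\mu_y((\det\Lambda_t)^n)&=0&&\text{if $y$ lies above }t\in\Sigma,\label{zero}\\
\mu_y((\det\Lambda)^n)&\ne0&&\text{if $y$ lies above $\eta$ and }\eps(\Lambda)\ne0.\label{nonzero}
\end{align}

\section{Proof of the Main Theorem}

\subsection{A Lemma on Weights}

\begin{lemma}\label{rigid}
Let $V_0$ be a finite-dimensional vector space over a field of characteristic zero, with an automorphism $\phi$, an endomorphism $N$ and a nonzero $\phi$-invariant linear form $\eps$. Let $V_0'$ be the sum of the generalized eigenspaces of $\phi$ for roots of unity. Assume that $N^2$ is injective on $V_0'\cap\ker\eps$.

Then there is $s\in V_0$ with $\eps(s)=1$ that lies in every subspace $\Lambda$, over any extension field, which is stable under a power of $\phi$ and satisfies $\eps(\Lambda)\ne0$ and $N^2\Lambda=0$.
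\end{lemma}

\begin{proof}
For such a $\Lambda$, the form $\eps$ is nonzero on $\Lambda\cap V_0'$. So $\Lambda$ contains a solution of the linear conditions $s\in V_0'$, $\eps(s)=1$, $N^2s=0$. By assumption these have at most one solution, which is then defined over the ground field.
\end{proof}

We apply this to the realization of $V$ at a closed point of the reduction of $\overline S$, with $\phi$ a linear Frobenius. If the point is not on the boundary, then $H$ is pure of weight $-2$ \cite{De,KM}, so $V_0'\cap\ker\eps=0$.

At a boundary point we use the weight--monodromy theorem for pure sheaves on curves. It says that the $j$-th graded piece of the monodromy filtration of $H$ is pure of weight $j-2$. See \cite[1.8.4]{De} for \'etale sheaves and \cite[Theorem 10.8]{Cr} for isocrystals. Thus $N^2$ is injective on the weight $0$ part of $H$, as required.

\subsection{Proof of Theorem \ref{main}}

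Choose two distinct large primes $\ell$ and $p$, with embeddings of $\overline k$ as in 3.1. It suffices to treat the $t\in\Sigma$ with $\dim\Lambda_t$ equal to a fixed $m$. We denote this subset again by $\Sigma$. In each residue disc we may ignore the centre.

\medskip\noindent{\bf Step 1:} {\it At $\ell$, the set $\Sigma$ lies in finitely many residue discs.}

Apply sections 3 and 4 at the prime $\ell$. The kernel $V'\subset V_\ell^\otimes$ of $\mu_\eta$ is $G_\eta$-stable. By Lemma \ref{spread} we may choose the chart so that it is $\Pi$-stable. Then $\ker\mu_y=V'$ for all $y$ above $\eta$.

The spectral norm of $A$ is attained at $\eta$. Hence the spectral norm of $\widehat A$ is the supremum over the points above $\eta$, as one sees from minimal polynomials over $A$. It follows that $\mu_y(V')=0$ for every $y\in\cM(\widehat A)$.

The pairs $(y,[w])\in\cM(\widehat A)\times\P(V_\ell^\otimes/V')(\Q_\ell)$ with $\mu_y(w)=0$ form a compact set. Its image in $\cM(A)$ is closed and misses $\eta$. This image contains $\Sigma\cap\cM(A)$ by (\ref{zero}), because $(\det\Lambda_t)^n\not\subset V'$ by (\ref{nonzero}). Every neighbourhood of $\eta$ in $\cM(A)$ contains all but finitely many residue discs of $\overline S$. This proves Step 1.

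\medskip\noindent{\bf Step 2:} {\it There is a $\Z_p$-lattice $V^\circ$ in the local system $V_p$ such that for every $t\in\Sigma$ the space $\Lambda_t$ contains some $v\in V_t^\circ$ with $\eps(v)=1$.}

Consider one of the discs of Step 1, with parameter $x$, over a Witt ring $W$ of residue characteristic $\ell$. The sheaf $V_p$ is lisse on $\Spec W[[x]][1/x]$. By Abhyankar's lemma, the fundamental group of this scheme is the tame Galois group of the field of Laurent series over the residue field. Let $\phi$ be a Frobenius element in it, and let $N$ be the logarithm of the monodromy.

For $t$ in the disc, the local Galois group of $t$ has open image in this group. So $\Lambda_t$ is stable under $N$ and under a power of $\phi$. An open subgroup of inertia acts trivially on $\Lambda_t\cap H_t$ and on the quotient, so $N^2\Lambda_t=0$.

By Lemma \ref{rigid}, all the $\Lambda_t$ of this disc contain one vector $s$ with $\eps(s)=1$. There are finitely many discs, hence finitely many such vectors. For $V^\circ$ take any lattice in the local system, multiplied by a sufficiently negative power of $p$.

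\medskip\noindent{\bf Step 3:} {\it At $p$, the set $\Sigma$ lies in finitely many closed discs of radius less than $1$.}

Take a chart at $p$. The $m$-dimensional subspaces $\Lambda\subset V_p$ containing some $v\in V^\circ$ with $\eps(v)=1$ form a compact set $\mathcal G$. The pairs $(y,\Lambda)\in\cM(\widehat A)\times\mathcal G$ with $\mu_y((\det\Lambda)^n)=0$ also form a compact set. Its image in $\cM(A)$ contains $\Sigma\cap\cM(A)$, by Step 2 and (\ref{zero}). It misses $\eta$, by (\ref{nonzero}).

This time the chart has not been shrunk, and finitely many charts cover $\overline S$. So $\Sigma$ lies in a compact subset of $\overline S^{\rm an}\setminus\{\eta\}$. That space is the disjoint union of the open residue discs, and Step 3 follows.

\medskip\noindent{\bf Step 4:} {\it Each of these closed discs contains finitely many points of $\Sigma$.}

Let $D$ be the ambient residue disc, and use (C). For $t\in\Sigma\cap D$, the space $D_{\rm st}(\Lambda_t)$, formed over a finite extension, is a subspace of $E_0\otimes K^{\rm ur}$. It is stable under $N$ and under a power of the linear Frobenius. It is killed by $N^2$ and not by $\eps$. By Lemma \ref{rigid} it contains a vector $s$ with $\eps(s)=1$ that does not depend on $t$.

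The Hodge filtration of $D_{\rm dR}(\Lambda_t)$ jumps only at $0$ and $-1$. Therefore
\begin{equation}\label{analytic}
\iota(s)(t)\in F^{-1}E_t,\qquad\iota(Ns)(t)\in F^{-1}E_t .
\end{equation}
These are analytic equations on $D$, and they do not involve the algebraic classes of $X_t$.

Suppose that (\ref{analytic}) has infinitely many solutions in a closed subdisc. Then it holds identically on $D$. So $\iota(s)$ and $\iota(Ns)$ span, over the meromorphic functions on $D$, a $\nabla$-stable subspace of $F^{-1}E$ on which $\eps$ is nonzero.

Let $E_\infty$ be the largest $\nabla$-stable subspace of $F^{-1}E\otimes k(S)$. It is obtained from $F^{-1}E$ by repeatedly replacing a subspace $E'$ with the kernel of the linear map $E'\to(E/E')\otimes\Omega^1$. Its formation thus commutes with extension of differential fields, and so $\eps(E_\infty)\ne0$.

Over $\C$, the flat sections of $E_\infty$ form a monodromy-stable subspace on which $\eps$ is nonzero. This subspace contains $T$. Hence $T\subset F^{-1}$, against (\ref{hyp}). This proves Step 4 and the theorem.\qed

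\section{Examples}

By Lemma \ref{mono} and Theorem \ref{main}, finiteness follows in each example once (\ref{hyp}) is checked.

\subsection{Surfaces Containing a Nodal Curve}

We use a degeneration of the kind introduced in \cite{Col,CL}.

\begin{proof}[Proof of Theorem \ref{pencil}]
Some $f_i$ has a zero on the normalization of $B_i$. Since the divisors cancel, there is a node $P$ of $B$ where the functions have orders $n$ and $-n$ on the two branches, with $n\ne0$. Choose local coordinates at $P$ with $\mathcal I_B=(z,xy)$.

The surfaces singular at $P$ form a hyperplane in $|\mathcal I_B(d)|$. Both $\mathcal I_B(d)$ and $\mathfrak m_P\mathcal I_B(d)$ are globally generated. So a general member $X_0$ of the hyperplane has an ordinary double point at $P$. It is smooth off $B$ by Bertini's theorem, and smooth at the other nodes of $B$. It is smooth along the rest of $B$ because a general section of a generated bundle of rank two on a curve has no zeros.

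A general pencil $X_t=\{F_t=0\}$ crosses the hyperplane at such an $X_0$. Near $P$ its total space is $a\,xy+zw=0$, where $a$ is a unit and $\partial w/\partial t\ne0$. This is a threefold node. A small resolution is a smooth family over a disc, and its exceptional curve $\delta$ represents the vanishing cycle.

The two branches of $B$ sweep out the planes $\{z=x=0\}$ and $\{z=y=0\}$. The small resolution blows up exactly one of them. So on the resolved family the divisors of the $f_i$ add up to $\pm n\delta$, and this is the residue of the class of the cycle along the central fibre. The local monodromy is therefore trivial on $H$ and equal to $1\pm n\delta\eps$ on $V$. Hence $\delta\in T$.

Since $d\ge4$, there is a form $g$ of degree $d-4$ with $g(P)\ne0$. Let $\Omega$ be the standard $3$-form on $\P^3$. The period of the holomorphic form $\Res(g\Omega/F_t)$ on $\delta$ is asymptotic to a nonzero multiple of the square root of the critical value of $F_t$ near $P$. So it is nonzero for small $t\ne0$. Thus $\delta$ is not of type $(1,1)$, and (\ref{hyp}) holds.
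\end{proof}

\noindent{\it Remark:} The degree condition is sharp. Let $B=X\cap\{x_0x_1x_2=0\}$ with $X$ general of degree $d$. Then $\mathcal I_B(d)$ is globally generated, but the tame symbol of $\{x_1/x_0,x_2/x_0\}$ is zero in $CH^2(X',1)$ for every smooth $X'\supset B$ of degree $d$.

For $d=4$ the pencil in the proof has non-constant periods, so its members with extra divisor classes are dense \cite{Og}. The cycle is indecomposable on all but finitely many of them.

\subsection{The Pencil through the Shioda Quintic}

Let $F_t$ be the quintic of Example 2. Put $Z_1=X_t\cap\{x_3=0\}$ and $Z_2=X_t\cap\{x_0=0\}$. These curves meet at $P=(0:1:0:0)$ and $Q=(0:0:1:0)$. Up to decomposable classes, the cycle of \cite[6.3]{MS} is
$$Z_t=Z_1\otimes f_1+Z_2\otimes f_2,\qquad f_1=(x_0^3x_2/x_1^4)^4,\quad f_2=(x_1/x_3)^{13},$$
with ${\rm div}f_1=52(P-Q)=-{\rm div}f_2$.

\begin{proof}[Proof of Theorem \ref{shioda}]
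Forgetting $x_3$ gives a Galois cover $q:X_0\to\P^2$ of degree $5$. Its group preserves both curves, fixes $f_1$, and multiplies $f_2$ by constants. So $5Z_0=q^*q_*Z_0$ modulo decomposable classes. Since $CH^2(\P^2,1)={\rm Pic}(\P^2)\otimes\C^*$, the cycle $Z_0$ is decomposable.

The surface $X_0$ has Picard number one \cite{Sh}, and hence so has the very general $X_t$. If (\ref{hyp}) fails, then $T=0$. By the proof of Lemma \ref{mono}, $F^0E$ then has a flat section on which $\eps$ is nonzero. We show that it has none. Put
$$\omega_t=\Res\frac{x_2^3\,\Omega}{x_0x_3F_t}.$$
Its residue on $Z_2$ is $\pm\frac14\dlog(x_3/x_1)$. Its residue on $Z_1$ is a linear combination of the forms $\dlog(x_i/x_j)$ with poles only at $P$ and $Q$, hence a multiple of $\dlog f_1$. The second residues at $P$ cancel. So $\omega_t$ is a section of $E$, and $\eps(\omega_t)$ is a nonzero constant. It lies in $F^0E$, because it differs from a logarithmic form with the same residues by a form without poles.

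Use $\partial F_t/\partial x_2=4x_1x_2^3+x_0^4$, and discard the exact form given by the $x_2$-derivative of $x_1^3/(x_0F_t)$. This gives
$$\nabla_{\partial_t}\omega_t=\tfrac14\Res\frac{x_0^3x_1^3\,\Omega}{F_t^2}.$$
Up to a scalar, a flat section would be $\omega_t+\Res(l_t\Omega/F_t)$ with $l_t$ linear. By Griffiths' description of the Hodge filtration \cite{Gr}, we would have
\begin{equation}\label{jac}
x_0^3x_1^3=4\,l_t\,x_3x_1^4
\end{equation}
in the Jacobian ring of $F_t$. The relations $x_i\,\partial F_t/\partial x_i=0$ for $i=0,1,2$ give $65\,x_0x_1^4=-64\,t\,x_3x_1^4$. So we may assume that $l_t$ does not involve $x_0$.

It is now enough to show that $x_0^3x_1^3$ and the three elements $x_ix_3x_1^4$, $i=1,2,3$, are linearly independent in the Jacobian ring at $t=0$. They are then independent for general $t$, which contradicts (\ref{jac}). At $t=0$ we have $x_1^4=-4x_0^3x_2$. So the four elements are nonzero multiples of
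$$x_0^3x_1^3,\qquad x_0^3x_1x_2x_3,\qquad x_0^3x_2^2x_3,\qquad x_0^3x_2x_3^2 .$$
The Hessian equals $20\cdot4160\,(x_0x_1x_2x_3)^3$ in the Jacobian ring and spans its socle. Each of the four monomials divides it, so each is nonzero. The diagonal automorphism of $F_0$ of order $65$ with weights $(16,-4,1,0)$ acts on them with the distinct weights $36,45,50,49$. Hence they are independent.
\end{proof}

\section{Further Remarks}

Let $S$ have any dimension, and let $c^{\rm tr}(Z_t)\ne0$ for one $t$. The Zilber--Pink philosophy predicts that the decomposable fibres lie over a proper Zariski closed subset of $S$. Theorem \ref{main} is this statement for curves. We have not proved it in higher dimension.

The argument uses $\dim S=1$ in several places. Two seem essential. In Step 2, a proper closed subset of the special fibre is finite, which bounds the denominators. In Step 4, the equations (\ref{analytic}) cut out a discrete set. Over a larger base they may define analytic subsets of positive dimension, and these can be Zariski dense.

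Our proof uses compactness and gives no bound for the number of decomposable fibres. In particular we do not know whether $t=0$ is the only smooth fibre in Theorem \ref{shioda} on which the cycle decomposes.

\begin{thebibliography}{CDKL}

\bibitem[An]{An} {\sc Y. Andr\'e}: Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part, {\it Compositio Math.} {\bf 82} (1992).

\bibitem[BU]{BU} {\sc G. Baldi} and {\sc D. Urbanik}: Effective atypical intersections and applications to orbit closures, preprint (2024).

\bibitem[Bl]{Bl} {\sc S. Bloch}: The moving lemma for higher Chow groups, {\it J. Algebraic Geom.} {\bf 3} (1994).

\bibitem[Br1]{Br1} {\sc O. Brinon}: Repr\'esentations cristallines dans le cas d'un corps r\'esiduel imparfait, {\it Ann. Inst. Fourier} {\bf 56} (2006).

\bibitem[Br2]{Br2} {\sc O. Brinon}: Repr\'esentations $p$-adiques cristallines et de de Rham dans le cas relatif, {\it M\'em. Soc. Math. Fr.} {\bf 112} (2008).

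\bibitem[BP]{BP} {\sc P. Brosnan} and {\sc G. Pearlstein}: On the algebraicity of the zero locus of an admissible normal function, {\it Compositio Math.} {\bf 149} (2013).

\bibitem[CDKL]{CDKL} {\sc X. Chen, C. Doran, M. Kerr} and {\sc J. Lewis}: Normal functions, Picard--Fuchs equations, and elliptic fibrations on K3 surfaces, {\it J. reine angew. Math.} {\bf 721} (2016).

\bibitem[CL]{CL} {\sc X. Chen} and {\sc J. Lewis}: The Hodge-$\cD$-conjecture for K3 and abelian surfaces, {\it J. Algebraic Geom.} {\bf 14} (2005).

\bibitem[Cm]{Cole} {\sc R. Coleman}: Ramified torsion points on curves, {\it Duke Math. J.} {\bf 54} (1987).

\bibitem[Col]{Col} {\sc A. Collino}: Griffiths' infinitesimal invariant and higher K-theory on hyperelliptic Jacobians, {\it J. Algebraic Geom.} {\bf 6} (1997).

\bibitem[Cr]{Cr} {\sc R. Crew}: Finiteness theorems for the cohomology of an overconvergent isocrystal on a curve, {\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 31} (1998).

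\bibitem[De]{De} {\sc P. Deligne}: La conjecture de Weil II, {\it Publ. Math. IHES} {\bf 52} (1980).

\bibitem[Fa]{Fa} {\sc G. Faltings}: Crystalline cohomology and $p$-adic Galois-representations, in {\it Algebraic analysis, geometry, and number theory}, Johns Hopkins Univ. Press (1989).

\bibitem[GH]{GH} {\sc Z. Gao} and {\sc P. Habegger}: The relative Manin--Mumford conjecture, arXiv:2303.05045.

\bibitem[Gr]{Gr} {\sc P. Griffiths}: On the periods of certain rational integrals I, II, {\it Ann. of Math.} {\bf 90} (1969).

\bibitem[dJ]{dJ} {\sc A. J. de Jong}: Homomorphisms of Barsotti--Tate groups and crystals in positive characteristic, {\it Invent. Math.} {\bf 134} (1998).

\bibitem[KM]{KM} {\sc N. Katz} and {\sc W. Messing}: Some consequences of the Riemann hypothesis for varieties over finite fields, {\it Invent. Math.} {\bf 23} (1974).

\bibitem[Ke]{Ke} {\sc K. Kedlaya}: Notes on isocrystals, {\it J. Number Theory} {\bf 237} (2022).

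\bibitem[KT]{KT} {\sc M. Kerr} and {\sc S. Tayou}: On the torsion locus of the Ceresa normal function, arXiv:2406.19366.

\bibitem[LV]{LV} {\sc B. Lawrence} and {\sc A. Venkatesh}: Diophantine problems and $p$-adic period mappings, {\it Invent. Math.} {\bf 221} (2020).

\bibitem[LZ]{LZ} {\sc B. Lawrence} and {\sc U. Zannier}: On the $p$-adic distribution of torsion values for a section of an abelian scheme, arXiv:1908.09050.

\bibitem[LYZ]{LYZ} {\sc Z. Liu, J. Yang} and {\sc K. Zuo}: Logarithmic crystalline representations, arXiv:2504.14246.

\bibitem[MaS]{MaS} {\sc S. Ma} and {\sc K. Sato}: Higher Chow cycles on some K3 surfaces with involution, arXiv:2309.16132.

\bibitem[MZ]{MZ} {\sc D. Masser} and {\sc U. Zannier}: Torsion anomalous points and families of elliptic curves, {\it Amer. J. Math.} {\bf 132} (2010).

\bibitem[MS]{MS} {\sc S. M\"uller-Stach}: Constructing indecomposable motivic cohomology classes on algebraic surfaces, {\it J. Algebraic Geom.} {\bf 6} (1997). Section numbers refer to the version of October 1995.

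\bibitem[NS]{NS} {\sc Y. Nemoto} and {\sc K. Sato}: Construction of higher Chow cycles on cyclic coverings of $\P^1\times\P^1$, Part II, arXiv:2603.04888.

\bibitem[Og]{Og} {\sc K. Oguiso}: Local families of K3 surfaces and applications, {\it J. Algebraic Geom.} {\bf 12} (2003).

\bibitem[Ra]{Ra} {\sc M. Raynaud}: Courbes sur une vari\'et\'e ab\'elienne et points de torsion, {\it Invent. Math.} {\bf 71} (1983).

\bibitem[Sen]{Sen} {\sc S. Sen}: Lie algebras of Galois groups arising from Hodge--Tate modules, {\it Ann. of Math.} {\bf 97} (1973).

\bibitem[Sh]{Sh} {\sc T. Shioda}: On the Picard number of a complex projective variety, {\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 14} (1981).

\bibitem[SZ]{SZ} {\sc J. Steenbrink} and {\sc S. Zucker}: Variation of mixed Hodge structure I, {\it Invent. Math.} {\bf 80} (1985).

\bibitem[Ta]{Ta} {\sc J. Tate}: $p$-divisible groups, in {\it Proceedings of a conference on local fields}, Springer (1967).

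\bibitem[Te]{Te} {\sc T. Terasoma}: Complete intersections with middle Picard number 1 defined over $\Q$, {\it Math. Z.} {\bf 189} (1985).

\end{thebibliography}
\end{document}
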